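# The supercritical Lin–Ni conjecture and the threshold p = 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lin–Ni conjecture for every $p>5$, in every dimension and every smooth bounded domain: for small $\lambda>0$, all positive Neumann solutions of $-\Delta u+\lambda u=u^p$ are constant. The threshold is sharp, since the conjecture fails in the ball of $\mathbb R^4$ for all $p$ slightly below $5$. The main tool is a universal gradient estimate for the Lane–Emden equation with $p>5$. It also implies that every positive solution of $-\Delta u=u^p$ in $\mathbb R^3$ with $p>5$ is radial. For classical solutions of the mean curvature equation, we prove the analogue of the conjecture for every $p>1$.

## 1. Introduction

Boscaggin, Colasuonno and De Coster [5] study a one-dimensional Neumann problem for the mean curvature operator, with model nonlinearity $u^p-\lambda u$. For every $p>1$ they find nonconstant positive solutions when $\lambda$ is large. Their paper belongs to a line of work (see [4]) that asks when such patterns exist if the growth of the nonlinearity is unrestricted. That work relies largely on ODE methods or symmetry.

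The basic problem in an arbitrary smooth bounded domain $\Omega\subset\mathbb R^N$ is
$$-\Delta u+\lambda u=u^p,\quad u>0\ \text{ in }\Omega,\qquad \partial_{\mathbf n}u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
The *Lin–Ni conjecture* [12] asserts that for small $\lambda>0$ the only solution is the constant $\lambda^{1/(p-1)}$. Solutions in our theorems are classical, and $N\ge3$ except in Theorem E.

### Previous results

Put $p_S=\frac{N+2}{N-2}$.

* For $p<p_S$ the statement was proved by Lin, Ni and Takagi [13].
* For $p=p_S$ it holds in convex domains of $\mathbb R^3$ (Zhu [21], Wei–Xu [20]). Wang, Wei and Yan showed that it fails in some nonconvex domains for every $N\ge3$ [18], and in balls for $N\ge4$ [19].
* For $p>p_S$ it is known for radial solutions in a ball (Lin–Ni [12], Miyamoto [14]). To my knowledge, it has not been proved for general solutions for any supercritical exponent, even in a ball.

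The obstacle is the lack of a priori estimates for the Lane–Emden equation
$$-\Delta u=u^p,\qquad u>0. \tag{1.2}$$
For $p>p_S$, the regularity and compactness theory of Pacard [15] and Wang–Wei [17] assumes an energy bound.

Entire solutions of (1.2) do not exist for $p<p_S$ (Gidas–Spruck [10]) and are radial for $p=p_S$ (Caffarelli–Gidas–Spruck [6]). For $p_S<p<\frac{N+1}{N-3}$, which means all $p>5$ when $N=3$, Zou [22] proved radial symmetry under the hypothesis $u=O(|x|^{-2/(p-1)})$.

### New results

**Theorem A.** *Let $p>5$. Let $\Omega$ be a smooth bounded domain in $\mathbb R^N$, or more generally a compact connected Riemannian manifold with smooth, possibly empty, boundary. There is $\lambda_0>0$ such that for $0<\lambda<\lambda_0$ every solution of (1.1) is constant.*

Together with the results above, this shows that the conjecture holds for all smooth bounded domains of $\mathbb R^3$ exactly when $p\ne5$. In convex domains of $\mathbb R^3$ it holds for every $p>1$.

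**Theorem B.** *Let $p>5$. There is $C=C(N,p)$ such that every solution of (1.2) in an open set $\Omega\subset\mathbb R^N$ satisfies*
$$\frac{|\nabla u|}{u}\le C\Big(u^{\frac{p-1}2}+\frac1{\operatorname{dist}(x,\partial\Omega)}\Big). \tag{1.3}$$
*Moreover, whenever $B_{2r}(x)\subset\Omega$,*
$$\int_{B_r(x)}\big(|\nabla u|^2+u^{p+1}\big)\le Cr^{N-2\frac{p+1}{p-1}}. \tag{1.4}$$

No assumption is made on energy, stability or Morse index. Estimate (1.3) fails for $p=5$ in every dimension, as the solution $3^{1/4}(1+x_1^2+x_2^2+x_3^2)^{-1/2}$ shows.

**Theorem C.** *Let $p>5$. Every solution of (1.2) in $\mathbb R^3$ is radially symmetric about some point.*

This completes the classification of positive entire solutions in dimension three.

**Theorem D.** *Let $N\ge4$ and $p_*=\frac{N+1}{N-3}$. There is $\varepsilon>0$ such that for every $p\in(p_*-\varepsilon,p_*)$:*

1. *Equation (1.2) has a solution $W(x,y)$ on $\mathbb R^{N-1}\times\mathbb R$ that is periodic and nonconstant in $y$, with $W\le C(1+|x|)^{3-N}$.*
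2. *For every $\lambda>0$, problem (1.1) in the unit ball of $\mathbb R^N$ has a sequence of solutions whose maxima tend to infinity.*

Part 1 shows that Zou's decay hypothesis cannot be dropped when $N\ge4$. For $N=4$ we have $p_*=5$, so part 2 shows that the threshold in Theorem A is sharp even for a ball. We do not decide the conjecture for the remaining exponents in $(p_S,5]$ when $N\ge4$.

For the operator of [5] there is no exceptional exponent.

**Theorem E.** *Let $p>1$ and $N\ge1$. Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain, and let $b\in C^2(\overline\Omega)$ be positive. The positive solutions $u\in C^2(\overline\Omega)$ of*
$$-\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=b(x)(u^p-\lambda u)\ \text{ in }\Omega,\qquad \partial_{\mathbf n}u=0\ \text{ on }\partial\Omega \tag{1.5}$$
*are uniformly bounded for $\lambda$ in bounded subsets of $(0,\infty)$. For small $\lambda>0$ they are constant.*

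### Method

We run the heat flow on the energy measure $|\nabla u|^2dx$ and estimate its entropy. For $p>5$, conservation of the stress tensor forces this measure to look at least $(N-2)$-dimensional at most scales. On the other hand, the universal $L^p$ bound confines the large values of $u$ to a set of codimension greater than $2$. Comparing the two facts bounds the energy.

Qualitative dimension bounds for measures under differential constraints appear in [1, 2]. The use of the heat flow for such bounds is due to Stolyarov [16]. The entropy inequality of Section 3 is the main new ingredient.

## 2. Preliminaries

In Sections 2–5 we assume $p>5$ and set
$$\alpha=\frac2{p-1},\qquad k=2+2\alpha=\frac{2(p+1)}{p-1}.$$
Then $\alpha p=2+\alpha$, $\ \frac12-\frac1{p+1}=\frac1k$, and $2<k<3$. Constants $c,C$ depend only on $N,p$ unless stated otherwise. So does the small number $\delta>0$, which is decreased finitely many times.

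To handle boundaries we allow Lipschitz coefficients. A **$\delta$-solution** in a ball $B$ is a positive function $u\in C^1(\overline B)\cap H^2(B)$ satisfying
$$-\operatorname{div}(a\nabla u)+\lambda u=u^p. \tag{2.1}$$
Here $a$ is a symmetric Lipschitz matrix field with $|a-I|+|\nabla a|\le\delta$, and $\lambda\in[0,\delta]$ is a constant. For $r\le1$, the rescaling $u_{y,r}(x)=r^\alpha u(y+rx)$ is a $\delta$-solution in the corresponding ball.

**Lemma 2.1.** *Let $1\le R\le3$ and let $u$ be a $\delta$-solution in $B_{R+1}$. Then*
$$\int_{B_R}u^p\le C\min\Big\{1,\ \int_{B_{R+1}}u,\ \ \|\nabla u\|_{L^2(B_{R+1})}+\delta\Big\}.$$

*Proof.* Let $\eta\in C_c^\infty(B_{R+1})$ be a cutoff equal to $1$ on $B_R$, and let $\beta=2p/(p-1)$. Testing with $\eta^\beta$ and integrating by parts twice gives $\int u^p\eta^\beta\le C\int u\eta^{\beta/p}$. This is the second bound, and Hölder's inequality gives the first. For the third, integrate by parts only once and use $\lambda u\le\delta(1+u^p)$. ∎

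The next lemma is a version of Pacard's $\varepsilon$-regularity theorem [15].

**Lemma 2.2.** *There is $\varepsilon_0>0$ such that every $\delta$-solution in $B_4$ with $u(0)\ge1$ satisfies $\int_{B_4}|\nabla u|^2\ge\varepsilon_0$.*

*Proof.* Suppose $\varepsilon:=\int_{B_4}|\nabla u|^2\le1$. Let $y$ maximize $(1-|x|)^\alpha u(x)$ on $\overline{B_1}$, and put $s=u(y)^{-1/\alpha}$. Then $s\le1-|y|$, and $u\le2u(y)$ on $B_{s/2}(y)$.

Replace $u$ by $u(y+a(y)^{1/2}x)$. This is a $C\delta$-solution in $B_2$ with $a(0)=I$. By Lemma 2.1, applied before the change of variables,
$$\int_{B_1}(|\nabla u|^2+u^2)\le C(\sqrt\varepsilon+\delta)^{2/p}. \tag{2.2}$$

Write $u_r=u_{0,r}$, $\ a_r(x)=a(rx)$ and $Z_r=r\partial_ru_r=\alpha u_r+x\cdot\nabla u_r$. Let $\phi=(1-|x|^2)_+^3$ and $\psi=6(1-|x|^2)_+^2$, so that $\nabla\phi=-x\psi$. Define $D(r)=\int_{B_1}|\nabla u_r|^2$ and
$$E(r)=\int\Big(\frac12a_r\nabla u_r\cdot\nabla u_r+\frac{\lambda r^2}2u_r^2-\frac{u_r^{p+1}}{p+1}\Big)\phi+\frac\alpha2\int u_r^2\psi .$$
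The function $E$ is locally Lipschitz on $(0,1]$. The equation gives, for a.e. $r$,
$$rE'(r)=\int Z_r\big(Z_r+(a_r-I)\nabla u_r\cdot x\big)\psi+\int\Big(\frac r2(\partial_ra_r)\nabla u_r\cdot\nabla u_r+\lambda r^2u_r^2\Big)\phi . \tag{2.3}$$
Since $|a_r-I|\le C\delta r$, it follows that $E'\ge-C\delta D$.

Testing the equation for $u_r$ with $u_r\phi$ shows that
$$E(r)=\frac1k\int\phi\, a_r\nabla u_r\cdot\nabla u_r+O\Big(\int_{B_1}u_r^2\Big).$$
By Lemma 2.1, therefore, $D(r/2)\le CE(r)+C$.

The number $S=\sup_{r\le1}D(r)$ is finite because $u\in C^1$. The preceding inequalities give $S\le C+C\delta S$, so $S\le C$. Using (2.2), we obtain
$$E(r)\le E(1)+C\delta\le C(\sqrt\varepsilon+\delta)^{2/p}\qquad(0<r\le1).$$

On the other hand, $u_s(0)=1$ and $u_s\le2$ on $B_{1/3}$. Hence $|\nabla u_s|\le C$ on $B_{1/4}$. For a small fixed $\kappa$ this gives $E(\kappa s)\ge c\kappa^{2\alpha}-C\kappa^{2\alpha+2}\ge c'>0$. If $\delta$ is small, $\varepsilon$ is therefore bounded below. ∎

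## 3. The entropy estimate

**Proposition 3.1.** *For each $\Lambda\ge1$ there is $C_\Lambda=C(N,p,\Lambda)$ such that every $\delta$-solution in $B_6$ satisfies*
$$\int_{B_1}|\nabla u|^2\le\frac1\Lambda\int_{B_2}|\nabla u|^2+C_\Lambda\mathcal M,\qquad\text{where }\ \mathcal M=\int_{B_2}(u+u^p).$$
*The number $\delta$ does not depend on $\Lambda$.*

*Proof.* Fix a cutoff $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$, $\ \zeta=1$ on $B_1$ and $|\nabla\zeta|\le C\sqrt\zeta$. Put
$$e=a\nabla u\cdot\nabla u,\qquad \mu=\zeta e\,dx,\qquad \mathcal E=\mu(\mathbb R^N).$$
We may assume that
$$\int_{B_2}e\le2\Lambda\mathcal E\qquad\text{and}\qquad\mathcal E\ge\mathcal M, \tag{3.1}$$
since otherwise the conclusion holds. We shall prove $\mathcal E\le C_\Lambda\mathcal M$. Note that $\mathcal M\le C$ by Lemma 2.1.

**Step 1. The stress tensor under the heat flow.** Let $P_t$ denote convolution with $G_t=(4\pi t)^{-N/2}\exp(-|x|^2/4t)$, and take $0<t\le1$. Define
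$$T_{ji}=\partial_ju\,(a\nabla u)_i,\qquad \rho=P_t(\zeta e)>0,\qquad A=\rho^{-1}P_t(\zeta T).$$
Then $\int\rho\,dx=\mathcal E$, $\ \operatorname{tr}A=1$ and $|A|\le C$. Also, $A$ lies within $C\delta$ of a positive semidefinite symmetric matrix.

Since $\rho$ and $\rho A$ solve the heat equation, $(\partial_t-\Delta)(\rho|A|^2)=-2\rho|\nabla A|^2$. Hence
$$Q(t):=\int\rho|\nabla A|^2dx\qquad\text{satisfies}\qquad\int_0^1Q\,dt\le C\mathcal E. \tag{3.2}$$
The function $\rho\exp(|x|^2/4t)$ is a Laplace transform of a positive measure, so it is log-convex in $x$. Thus
$$D^2\log\rho\ge-\frac1{2t}I. \tag{3.3}$$

Equation (2.1) gives
$$\partial_iT_{ji}=\partial_j\Big(\frac e2+\frac{\lambda u^2}2-\frac{u^{p+1}}{p+1}\Big)-\frac12(\partial_ja)\nabla u\cdot\nabla u$$
and $u^{p+1}=e+\lambda u^2-\frac12\operatorname{div}(a\nabla u^2)$. Combining them, we get in distributions
$$\partial_je-k\,\partial_iT_{ji}=\frac k2(\partial_ja)\nabla u\cdot\nabla u-\partial_j\Big(\lambda u^2+\frac{\operatorname{div}(a\nabla u^2)}{p-1}\Big). \tag{3.4}$$

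Put $R=\nabla\rho-k\operatorname{div}(\rho A)$, so that
$$(I-kA)\nabla\log\rho=k\operatorname{div}A+R/\rho. \tag{3.5}$$
Multiplying (3.4) by $\zeta$ and applying $P_t$ gives a decomposition $R=R_1+R_2$. Here $R_2$ comes from the last term of (3.4). The part $R_1$ comes from the first term on its right side and from commuting $\zeta$ with the derivatives on its left side.

We have $|R_1|\le CP_t(\sqrt\zeta\,e)$. By Cauchy–Schwarz, $|R_1|^2\le C\rho\,P_t(e\mathbf 1_{B_2})$. So (3.1) gives
$$\int|R_1|^2/\rho\le C\Lambda\mathcal E. \tag{3.6}$$

In $R_2$, integrate by parts until no derivative falls on $u^2$. At most one derivative falls on $a$. Since $|D^jG_t|\le Ct^{-3/2}G_{2t}$ for $j\le3$, we find
$$|R_2|\le Ct^{-(k+1)/2}h,\qquad h:=t^\alpha P_{2t}(u^2\mathbf 1_{B_2}). \tag{3.7}$$
Moreover,
$$h\le C,\qquad\int h^{p/2}dx\le t^{1+\alpha/2}\mathcal M. \tag{3.8}$$
The second bound is Jensen's inequality. For the first, Lemma 2.1 and scaling give $\int_{B_r(y)}u^2\le Cr^{N-2\alpha}$ for $y\in B_2$ and $r\le1$. Sum this against the Gaussian over a grid of mesh comparable to $\sqrt t$.

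**Step 2. Most of the energy lies where $\rho$ is large.** For $s>0$, test (2.1) with $\zeta(s-u)_+$. The function $\Gamma(u)=\int_0^u(s-\xi)_+d\xi$ is at most $su$, so
$$\mu(\{u<s\})\le-\int\Gamma(u)\operatorname{div}(a\nabla\zeta)+\lambda s\int\zeta u\le Cs\mathcal M .$$
Let $\tau=1/(32\Lambda)$ and $Y_t=\{u\ge t^{-\alpha/2},\ \zeta\ge\tau\}$. By (3.1), $\mu(\{\zeta<\tau\})\le\mathcal E/16$. Therefore
$$\mu(Y_t)\ge\tfrac{15}{16}\mathcal E-Ct^{-\alpha/2}\mathcal M .$$

Choose $t_1=t_1(\Lambda)\le1$ with $4\sqrt{t_1}\,\|\nabla\zeta\|_\infty\le\tau/2$. From now on $t\le t_1$. If $y\in Y_t$, Lemma 2.2 applied to $u_{y,\sqrt t}$ gives
$$\mu(B_{4\sqrt t}(y))\ge\tfrac14\tau\varepsilon_0\,t^{(N-k)/2}.$$
Fix $L=L(N)$ with $\int_{B_{L\sqrt t}}G_t\ge\frac{15}{16}$. Then there is $\sigma=\sigma(\Lambda)>0$ such that
$$\rho(x,t)\ge3\sigma t^{-k/2}\qquad\text{whenever }y\in Y_t\text{ and }|x-y|\le L\sqrt t .$$

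Fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. Let $\Psi(s)=\int_0^s\theta$, and define
$$\ell=\log\frac{t^{k/2}\rho}\sigma,\qquad m(t)=\int\rho\,\theta(\ell)\,dx,\qquad H(t)=\int\rho\,\Psi(\ell)\,dx\ge0 .$$
Both integrands have compact support. By Fubini's theorem,
$$m(t)\ge\tfrac{15}{16}\mu(Y_t)\ge\tfrac78\mathcal E-Ct^{-\alpha/2}\mathcal M. \tag{3.9}$$
Differentiating $H$ and using $\partial_t\rho=\Delta\rho$ and $k/2=1+\alpha$, we get
$$H'=(1+\alpha)\frac mt-J,\qquad J:=\int\rho\,(\theta+\theta')(\ell)\,|\nabla\ell|^2dx. \tag{3.10}$$

**Step 3. The bound on $J$.** This is the step that needs $k<3$. Fix $s_0\in(\frac13,\frac1k)$. Choose $\chi\in C_c^\infty((s_0,\infty))$ with $0\le\chi\le1$ and $\chi=1$ near $1/k$. Let $\Pi=\chi(A^{\rm sym})$, where $A^{\rm sym}$ is the symmetric part of $A$.

The eigenvalues of $A^{\rm sym}$ sum to $1$ and are at least $-C\delta$. For small $\delta$, at most two of them exceed $s_0$. Hence
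$$\Pi\ge0,\qquad\operatorname{tr}\Pi\le2,\qquad|\nabla\Pi|\le C|\nabla A|. \tag{3.11}$$
Since $1\le\chi(s)+C(1-ks)^2$ on $\mathbb R$, every vector $\xi$ satisfies
$$|\xi|^2\le\xi\cdot\Pi\xi+C|(I-kA)\xi|^2+C\delta^2|\xi|^2. \tag{3.12}$$

Observe that $\rho(\theta+\theta')\nabla\ell=\nabla(\rho\,\theta(\ell))$. Integrating by parts and using (3.3) and (3.11),
$$\int\rho(\theta+\theta')\nabla\ell\cdot\Pi\nabla\ell=-\int\rho\,\theta\,\big(\Pi:D^2\ell+\operatorname{div}\Pi\cdot\nabla\ell\big)\le\frac mt+C\sqrt{QJ}.$$
Now take $\xi=\nabla\ell$ in (3.12) and use (3.5):
$$J\le\frac mt+C\sqrt{QJ}+CQ+C\int_{\{\ell>0\}}\frac{|R|^2}\rho+C\delta^2J .$$
These constants do not depend on $\Lambda$. For small $\delta$, Young's inequality gives
$$J\le\Big(1+\frac\alpha8\Big)\frac mt+CQ+C\int_{\{\ell>0\}}\frac{|R|^2}\rho. \tag{3.13}$$

**Step 4. The remainder.** On $\{\ell>0\}$ we have $\rho>\sigma t^{-k/2}$. Let $\eta>0$, and use (3.7) and (3.8) on this set.

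* Where $h\le\eta$, we have $|R_2|^2/\rho\le C\eta^2\sigma^{-2}\rho/t$.
* Where $h>\eta$, we have $|R_2|^2/\rho\le C\sigma^{-1}t^{-1-k/2}$. This region has measure at most $\eta^{-p/2}t^{1+\alpha/2}\mathcal M$.

Therefore
$$\int_{\{\ell>0\}}\frac{|R_2|^2}\rho\le\frac{C\eta^2}{\sigma^2}\,\frac{\mathcal E}t+\frac C{\sigma\eta^{p/2}}\,t^{-1-\alpha/2}\mathcal M. \tag{3.14}$$

**Step 5. Conclusion.** Combine (3.6), (3.9), (3.10), (3.13) and (3.14). Since $(7/8)^2>3/4$, we can choose $\eta=\eta(\Lambda)$ so small that
$$H'(t)\ge\frac{3\alpha}4\,\frac{\mathcal E}t-C_\Lambda\big(Q(t)+\mathcal E+t^{-1-\alpha/2}\mathcal M\big)\qquad(0<t\le t_1).$$

Put $t_0=(\mathcal M/\mathcal E)^{2/\alpha}$. If $t_0\ge t_1$, then $\mathcal E\le C_\Lambda\mathcal M$ and we are done. Otherwise, integrate over $(t_0,t_1)$. Using (3.2) and $H(t_0)\ge0$, we get
$$H(t_1)\ge\tfrac32\,\mathcal E\log(\mathcal E/\mathcal M)-C_\Lambda\mathcal E .$$
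On the other hand, $\rho(\cdot,t_1)\le C_\Lambda\mathcal E$, $\ \Psi(s)\le s_+$ and $\mathcal M\le\min\{C,\mathcal E\}$. Hence
$$H(t_1)\le\mathcal E\log_+(C_\Lambda\mathcal E)\le\mathcal E\log(\mathcal E/\mathcal M)+C_\Lambda\mathcal E .$$
The two bounds give $\log(\mathcal E/\mathcal M)\le C_\Lambda$. ∎

## 4. Proofs of Theorems A and B

**Proposition 4.1.** *Every $\delta$-solution in $B_{10}$ satisfies $\int_{B_2}|\nabla u|^2\le C$. Moreover, there is $\varepsilon_1=\varepsilon_1(N,p)>0$ such that $u(0)\le\varepsilon_1$ implies $|\nabla u(0)|\le Cu(0)$.*

*Proof.* Let $S$ be the supremum of $r^{k-N}\int_{B_r(y)}|\nabla u|^2$ over all $r\le1$ and $y$ with $B_{8r}(y)\subset B_{10}$. It is finite because $u\in C^1(\overline{B_{10}})$.

For such $y$ and $r$, the ball $B_{2r}(y)$ is covered by at most $C$ balls $B_{r/2}(z)$ with $z\in B_{2r}(y)$. These balls are admissible in the definition of $S$. Applying Proposition 3.1 and Lemma 2.1 to $u_{y,r}$ therefore gives $S\le CS/\Lambda+C_\Lambda$. Taking $\Lambda$ large, we get $S\le C$. This proves the first claim.

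Since $u$ is a positive supersolution of $-\operatorname{div}(a\nabla\,\cdot)+\lambda$, the weak Harnack inequality [11, Theorem 8.18] gives $\int_{B_3}u\le Cu(0)$. By Lemma 2.1, $\mathcal M\le Cu(0)$. So for every $\Lambda\ge1$,
$$\int_{B_1}|\nabla u|^2\le C/\Lambda+C_\Lambda u(0).$$
Choose first $\Lambda$ and then $\varepsilon_1$ so that the right side is less than $8^{k-N}\varepsilon_0$ when $u(0)\le\varepsilon_1$. Lemma 2.2, applied to $u_{y,1/8}$ for $y\in B_{1/2}$, shows that $u\le8^\alpha$ on $B_{1/2}$.

In $B_{1/2}$, the function $u$ thus solves a linear equation with bounded potential. Harnack's inequality and the interior gradient estimate give $|\nabla u(0)|\le Cu(0)$. ∎

**Proof of Theorem B.** Here $a=I$ and $\lambda=0$, so rescaling by any $r>0$ is allowed. Apply Proposition 4.1 to $u_{x,r}$ with
$$r=\min\big\{\operatorname{dist}(x,\partial\Omega)/11,\ (\varepsilon_1/u(x))^{1/\alpha}\big\}.$$
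This gives $|\nabla u(x)|\le Cu(x)/r$, which is (1.3).

The gradient term in (1.4) is bounded by scaling and covering. To bound $\int u^{p+1}$, test the equation with $u$ times a cutoff and use Lemma 2.1. ∎

**Proof of Theorem A.** Constants now also depend on $\Omega$. Let $g$ be the metric.

Near an interior point take any coordinates. Near a boundary point take Fermi coordinates, with $x_N$ the distance to the boundary. In both cases replace $x_N$ by $\int_0^{x_N}\sqrt{\det g}\,(x',s)\,ds$. The volume form becomes Lebesgue measure, so (1.1) takes the form (2.1) with $a=(g^{ij})$.

In a boundary chart we still have $a^{iN}=0$ on $\{x_N=0\}$ for $i<N$. Extend these entries oddly in $x_N$. Extend $u$ and the other entries evenly. Then $a$ is Lipschitz. By the Neumann condition, the extended $u$ is a $C^1\cap H^2$ solution of (2.1).

By compactness there is $r_0>0$ with the following property. For all $x\in\overline\Omega$, $\ r\le r_0$ and $\lambda\le1$, after a linear change of variables making $a(x)=I$, the function $u_{x,r}$ is a $\delta$-solution in $B_{10}$. Take $r=\min\{r_0,\varepsilon_1^{1/\alpha}\}$. Proposition 4.1 gives $|\nabla\log u|\le C$ wherever $u\le1$. Thus $\log\min\{u,1\}$ is Lipschitz on $\overline\Omega$, with a constant independent of $u$ and $\lambda$.

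Since $\int(u^p-\lambda u)=0$, we have $\min u\le\lambda^{1/(p-1)}$. Hence $\min\{u,1\}\le C\lambda^{1/(p-1)}$ everywhere. For small $\lambda$ this means $u\le C\lambda^{1/(p-1)}$.

Let $\bar u$ be the mean of $u$. Testing with $u-\bar u$ and using Poincaré's inequality,
$$\int|\nabla u|^2\le\int(u^p-\bar u^p)(u-\bar u)\le C\lambda\int(u-\bar u)^2\le C\lambda\int|\nabla u|^2 .$$
So $u$ is constant when $\lambda$ is small. ∎

## 5. Proof of Theorem C

**Step 1. Behaviour at infinity.** By (1.3), the function $v=u^{-1/\alpha}$ is globally Lipschitz. Let $r_j\to\infty$. Along a subsequence, $u_{r_j}^{-1/\alpha}=v(r_j\,\cdot)/r_j$ converges locally uniformly to a Lipschitz function $v_\infty\ge0$ with $v_\infty(0)=0$. Lemma 2.1 and Fatou's lemma give
$$v_\infty^{-2-\alpha}\in L^1_{\rm loc}(\mathbb R^3). \tag{5.1}$$
On $\{v_\infty>0\}$, elliptic estimates give $u_{r_j}\to v_\infty^{-\alpha}$ in $C^2_{\rm loc}$.

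Formula (2.3) now reads $rE'=\int Z_r^2\psi$ for all $r>0$. By Theorem B, $E$ is bounded. Since $Z_{rs}(x)=s^\alpha Z_r(sx)$, for each fixed $S>0$ we have
$$\int_{B_{S/2}}Z_r^2\le C_S\big(E(2Sr)-E(Sr)\big)\to0\qquad\text{as }r\to\infty.$$
Hence $x\cdot\nabla v_\infty=v_\infty$ on $\{v_\infty>0\}$. By continuity along rays, $v_\infty$ is homogeneous of degree one.

Suppose $v_\infty$ vanished at a point other than $0$. It would then vanish on a ray, and be at most $C$ times the distance to that ray. This contradicts (5.1), because a ray has codimension $2$.

Therefore $v_\infty^{-\alpha}=|x|^{-\alpha}w(x/|x|)$, where $w$ is a smooth positive solution of
$$-\Delta_{S^2}w+\alpha(1-\alpha)w=w^p .$$
We use the following theorem of Bidaut-Véron and Véron [3, Theorem 6.1]: positive solutions of $-\Delta_{S^2}w+\beta w=w^p$ are constant if $0<(p-1)\beta<2$. Here $(p-1)\beta=2(1-\alpha)$, so $w^{p-1}=\alpha(1-\alpha)$.

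The sequence $r_j$ was arbitrary, so
$$|x|^2\,p\,u^{p-1}\to(2+\alpha)(1-\alpha)<2\qquad\text{as }|x|\to\infty .$$
In particular $u=O(|x|^{-\alpha})$, and by (1.3), $\nabla u=O(|x|^{-1-\alpha})$. Zou's theorem [22] now applies. We also give a short direct argument.

**Step 2. Moving planes.** Constants may now depend on $u$. Choose $R_0$ such that $pu^{p-1}\le2|x|^{-2}+C\mathbf 1_{B_{R_0}}$. For $s\ge0$, define on the half-space $\Sigma_s=\{x_1>s\}$
$$w_s(x)=u(x)-u(2s-x_1,x_2,x_3),\qquad\varrho=|x-(s,0,0)|,\qquad g=(x_1-s)/\varrho .$$
Then $\varrho\le|x|$ and $-\Delta g=2g/\varrho^2$.

The decay of $u$ (where $g\ge\frac12$) and of $\nabla u$ (where $g<\frac12$) gives $|w_s|\le Cg\varrho^{-\alpha}$ for large $\varrho$. So for $\varepsilon>0$, the function $z=(w_s-\varepsilon g)_+$ has bounded support and lies in $H_0^1(\Sigma_s)$. On $\{z>0\}$,
$$-\Delta(w_s-\varepsilon g)\le2\varrho^{-2}z+C\mathbf 1_{B_{R_0}}w_s .$$

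Test this with $z$, and use Hardy's inequality in the half-space, $\frac94\int z^2\varrho^{-2}\le\int|\nabla z|^2$. We get $\frac19\int|\nabla z|^2\le C\int_{B_{R_0}\cap\Sigma_s}(w_s)_+^2$. Apply Sobolev's inequality and let $\varepsilon\to0$:
$$\|(w_s)_+\|_6^2\le C\int_{B_{R_0}\cap\Sigma_s}(w_s)_+^2\le C\,\big|B_{R_0}\cap\Sigma_s\cap\{w_s>0\}\big|^{2/3}\,\|(w_s)_+\|_6^2 .$$
The constant here is independent of $s\ge0$. Hence $w_s\le0$ whenever the displayed measure is small enough. In particular this holds for $s\ge R_0$.

Let $\bar s\ge0$ be the least number such that $w_s\le0$ for all $s\ge\bar s$. If $\bar s>0$, then $w_{\bar s}\equiv0$. Otherwise the strong maximum principle would give $w_{\bar s}<0$ in $\Sigma_{\bar s}$, and the measure above would be small for all $s$ near $\bar s$.

So either $u$ has a plane of symmetry orthogonal to the $x_1$-axis, or $w_0\le0$. Repeating the argument from the opposite side, we obtain such a plane in every case. The same holds in every direction. All these planes contain the barycentre of the bounded set $\{u>u(0)/2\}$, so $u$ is radial about that point. ∎

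## 6. Proof of Theorem D

The notation in this section and the next is independent of the earlier sections, except that $\alpha=2/(p-1)$. We bifurcate with respect to the period, as Dancer [9] did for $-\Delta u+u=u^p$. To remove the degeneracy caused by scaling, we treat $p$ as an unknown.

### Setting

Let $m=N-1$, so that $p_*=\frac{m+2}{m-2}$. We work with functions on $\mathbb R^m\times(\mathbb R/2\pi\mathbb Z)$ that are even in each of $x_1,\dots,x_m,y$. Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and fix $q>N$. Let $X_\gamma$ and $Y$ be the spaces with norms
$$\|u\|_{X_\gamma}=\|\langle x\rangle^\gamma u\|_\infty,\qquad\|f\|_Y=\sup_{(x,y)}\langle x\rangle^{m+1}\|f\|_{L^q(B_1(x,y))} .$$
Put $X=X_{m-2}$, and note that $X_{m+1}\subset Y$.

For $\omega>0$ and $f\in Y$, let $K_\omega f$ be the solution of $(-\Delta_x-\omega\partial_y^2)v=f$ that tends to $0$ as $|x|\to\infty$. Split $f$ into its $y$-average and a remainder.

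* On the average, $K_\omega$ is the Newtonian potential. This equals $c|x|^{2-m}\int f+o(|x|^{2-m})$, uniformly on bounded subsets of $Y$. Its gradient is $O(|x|^{1-m})$.
* On the remainder, the Green function decays exponentially. So this part of $K_\omega f$ and its derivatives up to order two have finite $Y$-norm.

It follows that $K_\omega:Y\to X$ is compact and $\partial_y^2K_\omega:Y\to Y$ is bounded. The formula $K_{\omega+h}=K_\omega(I-h\,\partial_y^2K_\omega)^{-1}$ shows that $K_\omega$ is analytic in $\omega$.

Let $U=c_m\langle x\rangle^{2-m}$ be the standard solution of $-\Delta U=U^{p_*}$ in $\mathbb R^m$, and put $V=p_*U^{p_*-1}$. We use two classical facts about $-\Delta_x-V$.

* Its decaying kernel is spanned by the $\partial_iU$ and $Z=\frac{m-2}2U+x\cdot\nabla U$. Of these, only $Z$ is even.
* Its lowest eigenvalue $-\omega_*$ is negative and simple, with a radial, exponentially decaying eigenfunction $\varphi$.

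### Proof of part 1

The map
$$F(u,p,\omega)=u-K_\omega(u^p)$$
is analytic near $(U,p_*,\omega_*)$ in $X\times\mathbb R^2$. Indeed, there $u/U$ is uniformly close to $1$ and $p(m-2)>m+1$. Also $F(U,p_*,\omega)=0$ for all $\omega$.

Put $\Phi=\varphi\cos y$. At the base point, $D_uF=I-K_{\omega_*}V$ is Fredholm of index $0$. Expanding in Fourier modes in $y$ shows that its kernel is spanned by $Z$ and $\Phi$. By the symmetry of $K_{\omega_*}$, its range is the common kernel of the functionals
$$l_1(g)=\int gVZ,\qquad l_2(g)=\int gV\Phi .$$

Next, $\partial_pF=-K_{\omega_*}(U^{p_*}\log U)$. Thus $l_2(\partial_pF)=0$, and
$$l_1(\partial_pF)=-\int U^{p_*}Z\log U=-\frac{m-2}{2(p_*+1)}\int U^{p_*+1}\ne0 .$$
The last equality follows by differentiating $\int U^{p_*+1}\log U$ along the dilations of $U$.

Let $X'$ be a closed complement of $Z$ in $X$ that contains $\Phi$. On $X'\times\mathbb R$, the operator $D_{(u,p)}F$ has kernel spanned by $(\Phi,0)$, and its range is $\ker l_2$. The transversality condition holds:
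$$l_2(\partial_\omega D_uF[\Phi])=l_2(K_{\omega_*}\Phi)=\int\Phi^2\ne0 .$$

We now argue as Crandall and Rabinowitz [7]. Substitute
$$(u-U,\ p-p_*)=s\big((\Phi,0)+\xi\big), \tag{6.1}$$
with $\xi$ in a closed complement of $(\Phi,0)$ in $X'\times\mathbb R$. Then $s^{-1}F$ is analytic in $(s,\xi,\omega)$ and vanishes at $(0,0,\omega_*)$. Its derivative in $(\xi,\omega)$ at that point is invertible. The implicit function theorem gives an analytic curve of positive solutions $(u(s),p(s),\omega(s))$, with $u(s)=U+s\Phi+O(s^2)$. For small $s\ne0$ these solutions depend on $y$.

Multiply the equation by $u$ and by $x\cdot\nabla_xu$, and integrate. The decay described above makes the boundary terms vanish, and we get
$$\Big(\frac m{p+1}-\frac{m-2}2\Big)\int u^{p+1}=\omega\int(\partial_yu)^2>0 .$$
Hence $p(s)<p_*=p(0)$ for small $s\ne0$. So $p(s)$ covers an interval $(p_*-\varepsilon,p_*)$.

The dilation $(u,\omega)\mapsto(\kappa^\alpha u(\kappa x,y),\kappa^2\omega)$ preserves solutions. Using it to normalize $\omega=1$, we obtain $W$. This proves part 1.

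### Nondegeneracy of $W$

The function $p(s)$ is analytic and nonconstant, so $p'(s)\ne0$ for small $s\ne0$. We take $\varepsilon$ small enough that only such $s$ are needed.

For $s\ne0$, (6.1) is a local change of variables. So at a point of the curve, $DF$ restricted to $X'\times\mathbb R^2$ is onto and has a one-dimensional kernel. Its kernel on $X\times\mathbb R^2$ is therefore two-dimensional. That kernel contains
$$(u'(s),\,p'(s),\,\omega'(s))\qquad\text{and}\qquad(\alpha u+x\cdot\nabla_xu,\ 0,\ 2\omega).$$
The $(p,\omega)$-components of these two vectors are linearly independent. So the kernel contains no nonzero vector $(v,0,0)$. Consequently $I-K_1pW^{p-1}$ is injective on $X$.

Fix $\gamma<m-2$ with $p\gamma>m+1$. If $v\in X_\gamma$, then $W^{p-1}v\in X_{m+1}$, so $K_1(W^{p-1}v)\in X$. By the Fredholm alternative,
$$I-K_1pW^{p-1}\ \text{ is invertible on }X_\gamma. \tag{6.2}$$

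### Proof of part 2

Fix $\lambda>0$. Write the points of the unit ball $B\subset\mathbb R^N$ as $(\varrho\cos\vartheta,\varrho\sin\vartheta,z)$, where $\xi=(\varrho,z)$ lies in the half $\{\varrho>0\}$ of the unit ball of $\mathbb R^m$. Put $\xi_0=(1,0)$.

Let $\Theta$ be a Möbius map from the unit ball of $\mathbb R^m$ onto $\{x_1>0\}$. We choose it to commute with the reflections in the $z$-variables, with $\Theta(\xi_0)=0$, $\ \Theta(-\xi_0)=\infty$ and $D\Theta(\xi_0)$ orthogonal. For $n\in\mathbb N$, use the coordinates
$$(x,y)=(n\Theta(\xi),\,n\vartheta).$$

Given $f\in X_{m+1}$, regard it as a function on $B$ through these coordinates. Solve $(-\Delta+\lambda)v=n^2f$ in $B$ with Neumann conditions. By uniqueness, $v$ inherits the symmetries of $f$, so it is again a function of $(x,y)$. Extend it evenly in $x_1$, and by zero outside the range of the coordinates. Call the result $K^{(n)}f$. We claim that
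$$K^{(n)}\to K_1\quad\text{in the norm of }\mathcal L(X_{m+1},X_\gamma). \tag{6.3}$$

The Neumann Green function of $-\Delta+\lambda$ in $B$ is at most $C_\lambda|P-P'|^{1-m}$. Its integral over the circle $\{\xi'=\text{const}\}$ is at most $C|\xi-\xi'|^{2-m}$. So for $\|f\|_{X_{m+1}}\le1$,
$$|K^{(n)}f|\le Cn^2\int_{\mathbb R^m}\frac{|\xi-\xi'|^{2-m}}{(1+n|\xi'-\xi_0|)^{m+1}}\,d\xi'\le C\langle x\rangle^{2-m}. \tag{6.4}$$

Let $f_n$ be bounded in $X_{m+1}$, and pass to a subsequence converging weakly-$*$ to $f$. In the coordinates $(x,y)$, the Euclidean metric multiplied by $n^2$ converges smoothly to the flat metric on compact subsets of $\{x_1\ge0\}$. By (6.4) and elliptic estimates up to the boundary, $K^{(n)}f_n$ converges locally uniformly to the decaying solution of $-\Delta v=f$, which is $K_1f$. The same holds for $K_1f_n$. Since $\gamma<m-2$, the tails are uniformly small in $X_\gamma$. This proves (6.3).

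The map $(u,K)\mapsto u-K|u|^p$ is $C^1$ on $X_\gamma\times\mathcal L(X_{m+1},X_\gamma)$. By (6.2), (6.3) and the implicit function theorem, for large $n$ there are solutions $u_n=K^{(n)}|u_n|^p$ with $u_n\to W$ in $X_\gamma$.

Regarded as a function on $B$, the function $n^\alpha u_n$ is a bounded nonzero weak Neumann solution of $-\Delta v+\lambda v=|v|^p$. It is classical by elliptic regularity and positive by the maximum principle. Its maximum tends to infinity with $n$. ∎

## 7. Proof of Theorem E

Constants may depend on $\Omega$, $b$, $p$ and an upper bound for $\lambda$. Let $M=\max u$.

**Step 1. The uniform bound.** Let $\Sigma$ be the graph of $u$, with second fundamental form $\mathrm{II}$. Put $\nu=(1+|\nabla u|^2)^{-1/2}$ and $H=b\,(u^p-\lambda u)$. By Schauder theory, $u\in C^3(\Omega)$. The standard identities for a hypersurface of mean curvature $H$ (see [8]) give
$$\Delta_\Sigma u=-H\nu,\qquad|\nabla_\Sigma u|^2=1-\nu^2,$$
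$$\Delta_\Sigma\nu=\nabla_\Sigma H\cdot\nabla_\Sigma u-|\mathrm{II}|^2\nu\le|\nabla_\Sigma H|-\frac{H^2}N\nu .$$

Differentiating the Neumann condition tangentially gives $\big|\partial_{\mathbf n}|\nabla u|^2\big|\le C|\nabla u|^2$ on $\partial\Omega$. Hence $|\partial_{\mathbf n}\nu|\le C_\Omega$ there. Fix $d\in C^\infty(\overline\Omega)$ with outer normal derivative $\partial_{\mathbf n}d>C_\Omega$. Set
$$T=4N(2+\operatorname{osc}d),\qquad h=\tfrac12M^p\min b,\qquad G(s)=\frac{\big(T+h(s-M)\big)_+^2}{4NT},$$
and consider the function $P=\nu-G(u)+d$.

At a maximum point of $u$ we have $P\le\min d-1$. Where $G(u)=0$ we have $P>\min d$. On $\partial\Omega$ we have $\partial_{\mathbf n}P>0$. So $P$ attains its minimum at an interior point where $u>M-T/h$.

If $M$ is large, then at that point
$$h\le H\le Ch,\qquad|\nabla_\Sigma H|+|\Delta_\Sigma d|\le Ch,\qquad0\le G'\le\frac h{2N},\qquad G''=\frac{h^2}{2NT}.$$
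Since $T\ge1$ and $\nu+(1-\nu^2)\ge1$,
$$0\le\Delta_\Sigma P\le Ch-\frac{H^2}N\nu+G'H\nu-G''(1-\nu^2)\le Ch-\frac{h^2}{2NT}.$$
This bounds $h$, and hence $M$.

**Step 2. $M\to0$ as $\lambda\to0$.** Integrating (1.5) gives $\int bu^p=\lambda\int bu$. Hence $\|u\|_1\le C\lambda^{1/(p-1)}$.

Test (1.5) with $(u-s)_+$. By Step 1 and the inequality $\nu|\nabla u|^2\ge|\nabla u|-1$,
$$\|(u-s)_+\|_{W^{1,1}}\le C\,|\{u>s\}| .$$
By the Sobolev and Hölder inequalities, $y(s)=\int(u-s)_+$ satisfies $y\le C(-y')^{1+1/N}$ a.e. Integrating over $(0,M)$ gives $M\le C\|u\|_1^{1/(N+1)}$, which tends to $0$ with $\lambda$.

**Step 3. Rigidity.** Assume $M\le1$. Let $v$ be $u$ minus a median of $u$, so that $|v|\le1$. The $L^1$ Poincaré inequality applied to $v|v|$ gives
$$\int v^2\le C\int|v||\nabla v|\le\frac12\int v^2+C\int\min\{|\nabla u|,|\nabla u|^2\}.$$
Hence $\int v^2\le C\int\nu|\nabla u|^2$.

Let $\bar u$ be the mean of $u$ with weight $b$. Testing (1.5) with $u-\bar u$ gives
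$$\int\nu|\nabla u|^2\le pM^{p-1}\int b\,(u-\bar u)^2\le CM^{p-1}\int v^2 .$$
By Step 2, these two inequalities force $v\equiv0$ when $\lambda$ is small. ∎

## References

1. L. Ambrosio, H. M. Soner, *A measure theoretic approach to higher codimension mean curvature flows*, Ann. Scuola Norm. Sup. Pisa 25 (1997).
2. A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, *Dimensional estimates and rectifiability for measures satisfying linear PDE constraints*, Geom. Funct. Anal. 29 (2019).
3. M.-F. Bidaut-Véron, L. Véron, *Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations*, Invent. Math. 106 (1991).
4. D. Bonheure, B. Noris, T. Weth, *Increasing radial solutions for Neumann problems without growth restrictions*, Ann. Inst. H. Poincaré Anal. Non Linéaire 29 (2012).
5. A. Boscaggin, F. Colasuonno, C. De Coster, *Multiple bounded variation solutions for a prescribed mean curvature equation with Neumann boundary conditions*, arXiv:2010.00976.
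6. L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).
7. M. Crandall, P. Rabinowitz, *Bifurcation from simple eigenvalues*, J. Funct. Anal. 8 (1971).
8. K. Ecker, *Regularity Theory for Mean Curvature Flow*, Birkhäuser, 2004, Appendix A.
9. E. N. Dancer, *New solutions of equations on $\mathbb R^n$*, Ann. Scuola Norm. Sup. Pisa 30 (2001).
10. B. Gidas, J. Spruck, *Global and local behavior of positive solutions of nonlinear elliptic equations*, Comm. Pure Appl. Math. 34 (1981).
11. D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
12. C.-S. Lin, W.-M. Ni, *On the diffusion coefficient of a semilinear Neumann problem*, Lecture Notes in Math. 1340, Springer, 1988.
13. C.-S. Lin, W.-M. Ni, I. Takagi, *Large amplitude stationary solutions to a chemotaxis system*, J. Differential Equations 72 (1988).
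14. Y. Miyamoto, *Structure of the positive radial solutions for the supercritical Neumann problem $\varepsilon^2\Delta u-u+u^p=0$ in a ball*, J. Math. Sci. Univ. Tokyo 22 (2015).
15. F. Pacard, *Partial regularity for weak solutions of a nonlinear elliptic equation*, Manuscripta Math. 79 (1993).
16. D. Stolyarov, *Dimension estimates for vectorial measures with restricted spectrum*, arXiv:2010.14961; and *Hardy–Littlewood–Sobolev inequality for $p=1$*, Sb. Math. 213 (2022).
17. K. Wang, J. Wei, *Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems*, Int. Math. Res. Not. (2015).
18. L. Wang, J. Wei, S. Yan, *A Neumann problem with critical exponent in nonconvex domains and Lin–Ni's conjecture*, Trans. Amer. Math. Soc. 362 (2010).
19. L. Wang, J. Wei, S. Yan, *On Lin–Ni's conjecture in convex domains*, Proc. London Math. Soc. 102 (2011).
20. J. Wei, X. Xu, *Uniqueness and a priori estimates for some nonlinear elliptic Neumann equations in $\mathbb R^3$*, Pacific J. Math. 221 (2005).
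21. M. Zhu, *Uniqueness results through a priori estimates, I. A three dimensional Neumann problem*, J. Differential Equations 154 (1999).
22. H. Zou, *Symmetry of positive solutions of $\Delta u+u^p=0$ in $\mathbb R^n$*, J. Differential Equations 120 (1995).
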